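\documentclass[10pt]{article}

\usepackage{amssymb, amsmath}

\newtheorem{Thm}{Theorem}
\newtheorem{Cor}{Corollary}
\newtheorem{Prop}{Proposition}
\newtheorem{Fact}{Fact}

\newcommand{\R}{\mathbb{R}}
\newcommand{\la}{\lambda}
\newcommand{\e}{\varepsilon}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\pf}{\noindent{\bf Proof:} }
\newcommand{\eop}{\hfill$\square$\medskip}

\title{Tarski's plank problem on manifolds\\ of nonnegative curvature}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We define the relative width of a subset of a compact Riemannian manifold and prove a sharp plank theorem under the sole assumption that the sectional curvature is nonnegative: in dimension $n$, sets of total relative width $w<1$ leave at least a fraction $(1-w)^n$ of the volume uncovered. The zone conjecture of Fejes T\'oth, proved by Jiang and Polyanskii, is a special case. We deduce its extension to non-symmetric sets in the sense of Kadets, the isoparametric case of a conjecture of Glazyrin, Karasev and Polyanskii on zeros of polynomials, and a sharp plank theorem for the rotation group. The assumption on the curvature cannot be removed.
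\end{abstract}

\section{Introduction}

This paper solves the analogue of Tarski's plank problem on every compact Riemannian manifold of nonnegative sectional curvature. The problem asks whether thin sets placed in different directions can cover a space more economically than parallel ones. We show that they cannot, with the optimal constant, and we bound from below the volume which they leave uncovered. The bound does not depend on the number of sets.

To the best of our knowledge, sharp results of this kind were available only in normed spaces and on round spheres, and their proofs use the ambient linear structure. Here the sets are described through the distance alone, and the proof rests on Toponogov's comparison theorem. This gives new results on the sphere as well, because the sets need not be symmetric, nor bounded by hyperplanes.\\

We begin with the notation. Throughout, $M$ is a compact connected Riemannian manifold without boundary, of dimension $n\ge1$, with distance $d$ and normalized volume $\mu$. The closed ball of center $v$ and radius $\rho$ is $B(v,\rho)$, and $S^n$ is the unit sphere of $\R^{n+1}$. A set $V\subset M$ is {\it $D$-dense} if $d(x,V)\le D$ for all $x\in M$. The length of an interval $I$ is $|I|$.

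Let $P\subset M$. We call $\la\in(0,1)$ {\it admissible} for $P$ if there is a family of balls $B(v_i,\rho_i)$, with $\rho_i>0$, such that
\begin{equation}\label{adm}
\bigcup_i B(v_i,\rho_i)=M\qquad\hbox{and}\qquad P\cap\bigcup_i B\big(v_i,(1-\la)\rho_i\big)=\emptyset .
\end{equation}
The {\it relative width} $w(P)$ is the infimum of the admissible numbers, and $w(P)=1$ if there is none. In other words, $P$ is thin when it fits into the gaps opened by slightly shrinking the balls of a covering. Clearly $w$ is monotone under inclusion. For instance, $S^n$ is the union of two opposite hemispheres, and shrinking them by the factor $1-\la$ opens a zone of angular width $\la\pi$ around the equator.\\

In 1951, Bang \cite{Bang} answered Tarski's question: planks which cover a convex body have total width at least the minimal width of the body. In 1991, Ball \cite{Ball} proved, for symmetric bodies, the stronger statement that the widths of the planks, each divided by the width of the body in the same direction, add up to at least one. In 2005, Kadets \cite{Kad} replaced the planks by arbitrary convex sets: if these cover a Euclidean ball of radius $r$, then their inradii add up to at least $r$. All three proofs maximize a quadratic function over a set of choices, one for each covering set.

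In curved spaces the problem goes back to Fejes T\'oth \cite{FT}, who conjectured in 1973 that zones covering the sphere have total width at least $\pi$. Here a zone of width $2r$ is a set $\{x\in S^n;\ |\ip{x}{v}|\le\sin r\}$ with $v\in S^n$. Bang's theorem only gives $\sum\sin r_k\ge1$, while the conjecture asks for $\sum r_k\ge\pi/2$. In 2010, Bezdek and Schneider \cite{BS} obtained, by a volume estimate, the analogue of Kadets' theorem for spherically convex sets covering a cap of radius at least $\pi/2$. In 2017, Jiang and Polyanskii \cite{JP} proved the zone conjecture, combining Bang's argument with a procedure which merges zones. Ortega-Moreno \cite{OM} and Zhao \cite{Z} then treated zones of equal width by trigonometric polynomials. Developing this method, Glazyrin, Karasev and Polyanskii \cite{GKP} extended the theorem to spherical segments which are not centered on a great sphere. They also proved that a polynomial of degree $g$ which does not vanish identically on $S^n$ leaves some point of $S^n$ at distance at least $\pi/(2g)$ from its zeros on $S^n$, and they conjectured a version for several polynomials and unequal distances.\\

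We can now state our result.

\begin{Thm}\label{Main}
Assume that $M$ has nonnegative sectional curvature. Let $(P_k)$ be a finite or countable family of measurable subsets of $M$ with $\sum_k w(P_k)<1$. Then
\begin{equation}\label{Mainineq}
\mu\Big(M\setminus\bigcup_k P_k\Big)\ge\Big(1-\sum_k w(P_k)\Big)^n .
\end{equation}
In particular, finitely or countably many measurable sets which cover $M$ have total relative width at least $1$.
\end{Thm}

Both assertions are sharp. The sphere is covered by parallel segments with any prescribed relative widths of sum $1$ (see Fact \ref{band}). As for (\ref{Mainineq}), by Vitali's theorem any $M$ is covered by countably many arbitrarily small balls of total measure at most $1+\e$. If $P$ is the complement of the union of these balls shrunk by the factor $1-\la$, then $w(P)\le\la$ and $\mu(M\setminus P)\le(1+\e)^2(1-\la)^n$.

The following consequence does not mention widths.

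\begin{Cor}\label{dense}
Assume that $M$ has nonnegative sectional curvature. For $1\le k\le m$, let $V_k\subset M$ be closed and $D_k$-dense, with $D_k>0$, and let $\la_k>0$ with $\sum\la_k\le1$. Then there is $x\in M$ such that
$$
d(x,V_k)\le(1-\la_k)D_k\qquad\hbox{for every }k.
$$
\end{Cor}

\pf Let $0<t<1$. The balls of radius $D_k$ centered on $V_k$ cover $M$, so the set $\{x;\ d(x,V_k)>(1-t\la_k)D_k\}$ has relative width at most $t\la_k$. By Theorem \ref{Main}, some point $x_t$ lies in none of these $m$ sets. Any limit point of $x_t$ as $t\to1$ has the required property.\eop

For example, given $m$ closed $1$-dense sets, some point is within $1-1/m$ of each of them. For $M=S^n$, $V_k=\{v_k,-v_k\}$ and $D_k=\pi/2$, Corollary \ref{dense} is the theorem of Jiang and Polyanskii.

Theorem \ref{Main} concerns coverings of the whole manifold. It does not settle the problem of Bezdek and Schneider for caps smaller than a hemisphere, nor Bang's conjecture on relative widths for non-symmetric convex bodies.

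Section 2 estimates the relative width of several kinds of sets. Section 3 contains the applications to spheres and to the rotation group, and an example showing that Theorem \ref{Main} fails without the curvature assumption. The theorem is proved in section 4, which is independent of sections 2 and 3.

\section{Relative width on examples}

\subsection{Bands}

We say that $\theta:M\to[0,L]$ is a {\it height function of length} $L>0$ if there are non-empty closed sets $A,A'\subset M$ such that, for all $x\in M$,
$$
d(x,A)=\theta(x)\qquad\hbox{and}\qquad d(x,A')=L-\theta(x).
$$
Height functions play the role of linear forms, and the {\it bands} $\theta^{-1}(I)$, where $I\subset[0,L]$ is an interval, play the role of planks.

\begin{Fact}\label{band}
If $\theta$ is a height function of length $L$ and $I\subset[0,L]$ is an interval, then $w(\theta^{-1}(I))\le|I|/L$. Equality holds if $M$ has nonnegative sectional curvature.
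\end{Fact}

\pf Let $a\le b$ be the endpoints of $I$. For the inequality we may assume that $b-a<L$. Take $(b-a)/L<\la<1$, let $\alpha$ be the point of $[0,(1-\la)L]$ nearest to $(a+b-\la L)/2$, and put $\tau=\alpha/(1-\la)\in[0,L]$. Then $\alpha<a$ unless $\tau=0$, and $\alpha+\la L>b$ unless $\tau=L$.

Consider the balls of radius $\tau$ centered on $A$ and the balls of radius $L-\tau$ centered on $A'$, discarding those of radius zero. They cover $M$. After shrinking by the factor $1-\la$, the former lie in $\{\theta\le\alpha\}$ and the latter in $\{\theta\ge\alpha+\la L\}$. Hence $\la$ is admissible, which proves the inequality.

The complement of $I$ in $[0,L]$ consists of at most two intervals, of total length $L-|I|$. Their bands and the band $\theta^{-1}(I)$ cover $M$, so Theorem \ref{Main} gives the reverse inequality.\eop

On $S^n$, the distance to a point is a height function of length $\pi$. The angle with a linear subspace $E$, different from $\{0\}$ and $\R^{n+1}$, is a height function of length $\pi/2$, with $A=S^n\cap E$ and $A'=S^n\cap E^\perp$. Both are instances of the next example.

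\begin{Fact}\label{eik}
Let $F$ be a homogeneous polynomial of degree $g$ on $\R^{n+1}$, not constant on $S^n$, such that
\begin{equation}\label{eikeq}
|\nabla F(x)|^2=g^2|x|^{2g-2}.
\end{equation}
Then $\theta=\frac1g\arccos F$ is a height function of length $\pi/g$ on $S^n$.
\end{Fact}

\pf By Euler's identity, the gradient of the restriction of $F$ to $S^n$ has squared norm $g^2(1-F^2)$. So the maximum of $F$ on $S^n$ is $1$ and its minimum is $-1$. Let $A$ and $A'$ be the sets where they are attained. The function $\theta$ is continuous on $S^n$, and it is smooth with $|\nabla\theta|=1$ outside $A\cup A'$. It is therefore $1$-Lipschitz, which gives $d(x,A)\ge\theta(x)$ and $d(x,A')\ge\pi/g-\theta(x)$. For $x\notin A\cup A'$, the integral curves of $-\nabla\theta$ and $\nabla\theta$ issued from $x$ reach $A$ and $A'$ after the lengths $\theta(x)$ and $\pi/g-\theta(x)$. This gives equality outside $A\cup A'$, and then everywhere by continuity, since $A\cup A'$ has empty interior.\eop

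Equation (\ref{eikeq}) holds for the Cartan--M\"unzner polynomials, whose regular level sets are the isoparametric hypersurfaces of the sphere \cite{Mu}.

\begin{Fact}\label{sub}
Let $q:M\to N$ be a Riemannian submersion between compact connected manifolds. If $\theta$ is a height function on $N$, then $\theta\circ q$ is a height function on $M$ of the same length.
\end{Fact}

\pf The map $q$ does not increase lengths, and every path in $N$ has a horizontal lift of the same length starting at any point above its origin. Thus $d(x,q^{-1}(A))=d(q(x),A)$ for every non-empty closed $A\subset N$.\eop

\subsection{Convex sets around the origin}

A zone of width $2r$ is the trace on the sphere of a slab whose inradius $\sin r$ is attained at the origin. This is the only property of the slab that we need.

\begin{Fact}\label{conv}
Let $C\subset\R^{n+1}$ be closed and convex and let $0<r<\pi/2$. Assume that the Euclidean ball of radius $\sin r$ centered at the origin is a ball of largest radius contained in $C$. Then
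$$
w(C\cap S^n)\le\frac{2r}{\pi}.
$$
\end{Fact}

\pf Let $V=\{v\in S^n;\ (\sin r)v\in\partial C\}$. This compact set is not contained in any open hemisphere $\{\ip{\cdot}{e}>0\}$. Otherwise a small translation in the direction $-e$ would bring the ball into the interior of $C$, where it could be enlarged. Hence the balls $B(v,\pi/2)$, $v\in V$, cover $S^n$.

For $v\in V$, a supporting hyperplane of $C$ at $(\sin r)v$ also supports the inscribed ball, so $C\subset\{\ip{\cdot}{v}\le\sin r\}$. Thus every point of $C\cap S^n$ is at distance at least $\pi/2-r$ from $V$, and every $\la\in(2r/\pi,1)$ is admissible.\eop

\subsection{Tubes}

\begin{Fact}\label{tube}
Let $H\subset M$ be non-empty and $0<\delta<R$. Assume that $M$ is covered by balls $B(v_i,\rho_i)$ with $R\le\rho_i\le d(v_i,H)$. Then the tube $\{x;\ d(x,H)\le\delta\}$ has relative width at most $\delta/R$.
\end{Fact}

\pf If $\delta/R<\la<1$, the points of $B(v_i,(1-\la)\rho_i)$ are at distance at least $\la\rho_i>\delta$ from $H$.\eop

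The hypothesis holds for a hypersurface along which a ball of radius $R$ rolls freely on both sides. So, in nonnegative curvature, tubes of radii $\delta_k$ around such hypersurfaces can cover $M$ only if $\sum\delta_k/R_k\ge1$.

\section{Covering theorems}

\subsection{Spheres}

Theorem \ref{Main} and Fact \ref{conv} give a theorem which is to the zone conjecture what Kadets' theorem is to Bang's theorem for the ball.

\begin{Cor}\label{kadets}
For $1\le k\le m$, let $C_k\subset\R^{n+1}$ be a closed convex set with a largest inscribed ball centered at the origin, of radius $\sin r_k$, where $0<r_k<\pi/2$. If the sets $C_k$ cover $S^n$, then
$$
r_1+\dots+r_m\ge\frac{\pi}{2}.
$$
If $r=r_1+\dots+r_m<\pi/2$, the uncovered part of $S^n$ has measure at least $(1-2r/\pi)^n$.
\end{Cor}

In this situation Kadets' theorem gives only $\sum\sin r_k\ge1$. The constant $\pi/2$ is attained by adjacent zones whose normals lie in a common $2$-plane. The exponent $n$ is also optimal, since a single zone of width $\pi-2\e$ leaves uncovered two caps of radius $\e$.\\

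The conjecture of Glazyrin, Karasev and Polyanskii \cite{GKP} states that, for polynomials $Q_k$ which do not vanish identically on $S^n$ and numbers $\delta_k>0$ with $\sum\delta_k\deg Q_k\le\pi/2$, some point of $S^n$ is at distance at least $\delta_k$ from the zeros of $Q_k$ on $S^n$, for every $k$. Their results cover affine $Q_k$, and equal $\delta_k$. We obtain the conclusion, with arbitrary $\delta_k$, for all isoparametric hypersurfaces.

\begin{Cor}\label{poly}
For $1\le k\le m$, let $F_k$ be a polynomial of degree $g_k$ as in Fact \ref{eik}, let $c_k\in[-1,1]$ and let $H_k=\{x\in S^n;\ F_k(x)=c_k\}$. If $\delta_k>0$ and $\sum\delta_kg_k\le\pi/2$, then there is $x\in S^n$ with $d(x,H_k)\ge\delta_k$ for every $k$.
\end{Cor}

\pf Let $0<t<1$. The set $H_k$ is a level set of a height function of length $\pi/g_k$, which is $1$-Lipschitz. So the $t\delta_k$-neighbourhood of $H_k$ lies in the band of an interval of length at most $2t\delta_k$. By Fact \ref{band} its relative width is at most $2t\delta_kg_k/\pi$. These numbers add up to less than $1$, so the neighbourhoods do not cover $S^n$. We let $t\to1$ and use compactness.\eop

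The constant $\pi/2$ cannot be increased, as one sees by taking suitable levels of a single polynomial. Sets of the different kinds in section 2 may of course be used together in one covering.

\subsection{The rotation group}

\begin{Cor}\label{rot}
Let $N\ge2$ and let $u_1,v_1,\dots,u_m,v_m$ be unit vectors of $\R^N$.

\noindent
i) If $I_k\subset[0,\pi]$ are intervals of total length $\ell<\pi$, then the set of rotations $U\in SO(N)$ such that $\arccos\ip{Uu_k}{v_k}\notin I_k$ for every $k$ has Haar probability at least $(1-\ell/\pi)^{N(N-1)/2}$.

\noindent
ii) If $r_k>0$ and $\sum r_k\le\pi/2$, there is $U\in SO(N)$ with $|\ip{Uu_k}{v_k}|\ge\sin r_k$ for every $k$.
\end{Cor}

\pf Give $SO(N)$ the metric $\ip{X}{Y}=\frac12{\rm tr}(X^TY)$. It is bi-invariant, so its sectional curvature is nonnegative. For a unit vector $u$, the map $U\mapsto Uu$ is a Riemannian submersion onto $S^{N-1}$. Indeed, the horizontal vectors at the identity are the matrices $X=hu^T-uh^T$ with $h\perp u$, for which $|X|=|h|$ and $Xu=h$, and the same holds at the other points by left invariance. By Fact \ref{sub}, $U\mapsto\arccos\ip{Uu_k}{v_k}$ is a height function of length $\pi$. So {\it i)} follows from Fact \ref{band} and Theorem \ref{Main}. For {\it ii)}, take $I_k=[\pi/2-tr_k,\pi/2+tr_k]$ and let $t$ increase to $1$.\eop

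When the $u_k$ are all equal, {\it ii)} is again the zone theorem. In particular the constant $\pi/2$ is optimal.

\subsection{The role of the curvature}

\begin{Prop}\label{counter}
There is a compact connected Riemannian surface without boundary which is covered by three closed sets of total relative width less than $1$.
\end{Prop}

\pf We first build a metric graph $\Gamma$. Its vertices are the triples $s=(s_1,s_2,s_3)$ of nonnegative integers such that
$$
\nu(s):=s_1+s_2+s_3+\min(s_1,s_2,s_3)\le100 .
$$
Two vertices $s,s'$ are joined by an edge of length $1$ when $\max_k|s_k-s'_k|=1$. Let $a_k$ be the vertex whose $k$-th coordinate is $100$.

Let $s$ be a vertex with $s_k<100$. Define $s'$ by adding $1$ to $s_k$ and subtracting $1$ from each of the two other coordinates which is positive. If both are positive, the sum of the coordinates drops by $1$ and their minimum grows by at most $1$. If exactly one is positive, the sum and the minimum are unchanged. If none is positive, $\nu(s')=s_k+1\le100$. So $s'$ is always a vertex adjacent to $s$. It follows that $\Gamma$ is connected and that $d(s,a_k)=100-s_k$.

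Every vertex has $\min_ks_k\le25$. Hence every point of $\Gamma$ is within $100.5$ of each $a_k$, and at distance at least $74.5$ from one of them.

Replacing the edges by sufficiently thin tubes, we get a closed surface $M$ and a map from $M$ onto $\Gamma$ which changes distances by at most $1/2$. Let $v_k$ be a preimage of $a_k$. Then $B(v_k,101)=M$, and the three sets $P_k=\{x;\ d(x,v_k)\ge74\}$ cover $M$. Each has relative width at most $27/101$.\eop

\section{Proof of Theorem \ref{Main}}

We choose one ball in each covering so as to minimize a weighted variance of the centers, corrected by the radii, and we show that the center of mass of these centers avoids all the sets $P_k$. In Euclidean space, with $\sum\la_k=1$, this variance is $\sum\la_k|v_k|^2-|\sum\la_kv_k|^2$, so the choice is an intrinsic form of the one made by Bang \cite{Bang} and Kadets \cite{Kad}. The volume is then estimated through a contact set with squared distance functions, as in the work of Cabr\'e \cite{Cab} and of Cordero-Erausquin, McCann and Schmuckenschl\"ager \cite{CMS}.

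We say that $\xi\in T_xM$ {\it points to} $v$ if $\exp_x\xi=v$ and $|\xi|=d(x,v)$. We use two known results. The first is the hinge form of Toponogov's theorem, in which only one of the two geodesics has to be minimizing.

\medskip\noindent
{\bf Theorem} \cite[Theorem 2.2]{CE}. {\it Assume that $M$ has nonnegative sectional curvature. If $\xi\in T_xM$ points to $v$, then
\begin{equation}\label{top}
d(\exp_xh,v)\le|\xi-h|\qquad\hbox{for every }h\in T_xM .
\end{equation}}

\noindent
{\bf Proposition} \cite[Proposition 2.5]{CMS}. {\it If $x$ belongs to the cut locus of $y$, then
$$
\inf_{0<|h|<1}\frac{d(\exp_xh,y)^2+d(\exp_x(-h),y)^2-2d(x,y)^2}{|h|^2}=-\infty .
$$}

From now on $M$ has nonnegative sectional curvature. For $a>0$, let $\mathcal C_a$ be the class of continuous functions $g:M\to\R$ such that, for every $x\in M$, there is $p\in T_xM$ with
\begin{equation}\label{class}
g(\exp_xh)\le g(x)-2\ip{p}{h}+a|h|^2\qquad\hbox{for every }h\in T_xM .
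\end{equation}
We call such a vector $p$ a {\it slope} of $g$ at $x$. Then $t\,\mathcal C_a\subset\mathcal C_{ta}$ for $t>0$, and $\mathcal C_a+\mathcal C_b\subset\mathcal C_{a+b}$, the slopes being multiplied or added accordingly. By (\ref{top}), the function $d(\cdot,v)^2$ is in $\mathcal C_1$, and any vector pointing to $v$ is a slope. Taking $h=p/a$ in (\ref{class}) gives
\begin{equation}\label{descent}
\min_Mg\le g(x)-\frac{|p|^2}{a}.
\end{equation}
In particular, every slope at a minimum point is zero.

The proof has three steps.\\

\noindent{\bf Step 1: One covering.}\\

Let $0<\la<1$ and let $B(v_i,\rho_i)$, $1\le i\le N$, be a finite covering of $M$. Define
\begin{equation}\label{power}
f(x)=\min_{1\le i\le N}\Big(d(x,v_i)^2-(1-\la)\rho_i^2\Big).
\end{equation}
Then $f\in\mathcal C_1$: if the minimum at $x$ is attained for the index $i$, any vector pointing to $v_i$ is a slope of $f$ at $x$.

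\begin{Prop}\label{key}
Let $g\in\mathcal C_{1-\la}$. Every minimum point of $g+\la f$ belongs to $\bigcup_iB(v_i,(1-\la)\rho_i)$.
\end{Prop}

\pf We compare the minimum of $g+\la f$ with that of $g$, first from above. Let $z$ be a minimum point of $g$, so that $0$ is a slope of $g$ at $z$. Choose $j$ with $z\in B(v_j,\rho_j)$ and a vector $\eta\in T_zM$ pointing to $v_j$. The point $z'=\exp_z(\la\eta)$ is at distance $(1-\la)|\eta|$ from $v_j$. Hence
\begin{eqnarray*}
g(z')+\la f(z')&\le&\min g+(1-\la)\la^2|\eta|^2+\la(1-\la)^2|\eta|^2-\la(1-\la)\rho_j^2\\
&=&\min g+\la(1-\la)\big(|\eta|^2-\rho_j^2\big).
\end{eqnarray*}
Since $|\eta|\le\rho_j$, we get
\begin{equation}\label{upper}
\min(g+\la f)\le\min g .
\end{equation}

Now let $x$ be a minimum point of $g+\la f$. Let $i$ attain the minimum in (\ref{power}) at $x$, let $\xi\in T_xM$ point to $v_i$, and let $p$ be a slope of $g$ at $x$. Then $p+\la\xi$ is a slope of $g+\la f$ at a minimum point, so $p=-\la\xi$. By (\ref{descent}), $g(x)\ge\min g+\la^2|\xi|^2/(1-\la)$. Therefore
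\begin{eqnarray*}
g(x)+\la f(x)&\ge&\min g+\frac{\la^2}{1-\la}|\xi|^2+\la|\xi|^2-\la(1-\la)\rho_i^2\\
&=&\min g+\frac{\la}{1-\la}\big(|\xi|^2-(1-\la)^2\rho_i^2\big).
\end{eqnarray*}
Together with (\ref{upper}), this gives $d(x,v_i)=|\xi|\le(1-\la)\rho_i$.\eop

\noindent{\bf Step 2: Construction of uncovered points.}\\

By monotone convergence it is enough to treat a finite family $P_1,\dots,P_m$. Choose $\la_k>w(P_k)$ such that $\Lambda=\sum\la_k<1$, and put $\kappa=1-\Lambda$. We shall find a compact set $U$, disjoint from all the $P_k$, with $\mu(U)\ge\kappa^n$. Letting $\la_k$ decrease to $w(P_k)$ then gives (\ref{Mainineq}).

For each $k$, some $\la_k'<\la_k$ is admissible for $P_k$. Multiply the radii of a corresponding covering by $(1-\la_k')/(1-\la_k)>1$. The interiors of the new balls cover $M$, so finitely many of them do. In this way we obtain a finite covering which satisfies (\ref{adm}) for $P_k$ and $\la_k$. Let $f_k$ be the function (\ref{power}) associated with this covering and with $\la_k$. For $y\in M$ set
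$$
G=\sum_{k=1}^m\la_kf_k\in\mathcal C_\Lambda,\qquad \Phi_y=G+\kappa\,d(\cdot,y)^2\in\mathcal C_1 .
$$
The set
$$
Z=\{(x,y)\in M\times M;\ x\hbox{ is a minimum point of }\Phi_y\}
$$
is compact. Let $U$ be its projection on the first factor. For every $k$ and $y$, the function $\Phi_y-\la_kf_k$ belongs to $\mathcal C_{1-\la_k}$. So Proposition \ref{key} shows that $U\cap P_k=\emptyset$. As $U$ is not empty, this already proves that the sets $P_1,\dots,P_m$ do not cover $M$.\\

\noindent{\bf Step 3: The volume of $U$.}\\

For $x\in U$ fix a slope $p(x)$ of $G$ at $x$. If $(x,y)\in Z$ and $\xi\in T_xM$ points to $y$, then $p(x)+\kappa\xi$ is a slope of $\Phi_y$ at a minimum point, so
\begin{equation}\label{crit}
p(x)=-\kappa\xi .
\end{equation}
Thus $y=\exp_x(-p(x)/\kappa)$ is determined by $x$, and $Z$ is the graph of a map $T:U\to M$. This map is continuous because its graph is compact, and it is onto because each $\Phi_y$ attains its minimum.

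For $(x,y)\in Z$ and $h\in T_xM$, the minimality of $x$ gives
$$
\kappa\big(d(\exp_xh,y)^2-d(x,y)^2\big)\ge G(x)-G(\exp_xh)\ge2\ip{p(x)}{h}-\Lambda|h|^2 .
$$
Adding these inequalities for $h$ and $-h$ and using the proposition of \cite{CMS} quoted above, we see that $x$ is not in the cut locus of $y$. So $d^2$ is smooth in a neighbourhood of $Z$. By compactness there is $\e>0$ such that $d^2$ is smooth, with uniformly bounded third derivatives, on all the sets $B(x,\e)\times B(y,\e)$ with $(x,y)\in Z$. Choose $0<\delta_0\le\e$ such that $d(Tx,Tx')\le\e$ whenever $x,x'\in U$ and $d(x,x')\le\delta_0$.

We claim that there is a constant $C$ such that, for these pairs,
\begin{equation}\label{lip}
\kappa\,d(Tx,Tx')\le d(x,x')+C\,d(x,x')^2 .
\end{equation}
Write $y=Tx$, $y'=Tx'$ and $D=d(x,x')$. Let $\xi,\eta\in T_xM$ point to $y$ and $y'$ respectively, and put $E=|\eta-\xi|$. Define $E'$ in the same way at $x'$. By symmetry we may assume that $E\le E'$. By (\ref{top}), $d(y,y')\le E$.

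By (\ref{crit}), the vector $\kappa(\eta-\xi)$ is a slope of $\Phi_{y'}$ at $x$. Hence (\ref{descent}) gives the first of the two inequalities
$$
\kappa^2E^2\le\Phi_{y'}(x)-\Phi_{y'}(x'),\qquad \kappa^2E'^2\le\Phi_y(x')-\Phi_y(x),
$$
and the second is obtained by exchanging the two points. When we add them, $G$ cancels and we find
$$
2\kappa E^2\le\varphi(x')-\varphi(x),\qquad\hbox{where }\ \varphi=d(\cdot,y)^2-d(\cdot,y')^2 .
$$
We have $\nabla\varphi(x)=2(\eta-\xi)$. On $B(x,\e)$, the bound on the third derivatives shows that the Hessian of $\varphi$ has norm at most $4C\,d(y,y')\le4CE$, with $C$ independent of $x$ and $x'$. Taylor's formula along a shortest geodesic from $x$ to $x'$ yields
$$
2\kappa E^2\le2ED+2CED^2 .
$$
So $\kappa E\le D+CD^2$, which proves (\ref{lip}).

Finally let $0<\delta\le\delta_0$, and split $U$ into finitely many disjoint Borel sets of diameter at most $\delta$. On each of them $T$ is Lipschitz with constant $(1+C\delta)/\kappa$. Since $\mu$ is a multiple of the $n$-dimensional Hausdorff measure and $T(U)=M$, we obtain
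$$
1=\mu\big(T(U)\big)\le\Big(\frac{1+C\delta}{\kappa}\Big)^n\mu(U).
$$
Letting $\delta\to0$ gives $\mu(U)\ge\kappa^n$. This completes the proof of Theorem \ref{Main}.\eop

\begin{thebibliography}{CMS}

\bibitem[Bal]{Ball} K. Ball, {\it The plank problem for symmetric bodies}, Invent. Math. 104 (1991), 535--543.

\bibitem[Ban]{Bang} T. Bang, {\it A solution of the ``plank problem''}, Proc. Amer. Math. Soc. 2 (1951), 990--993.

\bibitem[BS]{BS} K. Bezdek and R. Schneider, {\it Covering large balls with convex sets in spherical space}, Beitr\"age Algebra Geom. 51 (2010), 229--235.

\bibitem[C]{Cab} X. Cabr\'e, {\it Nondivergent elliptic equations on manifolds with nonnegative curvature}, Comm. Pure Appl. Math. 50 (1997), 623--665.

\bibitem[CE]{CE} J. Cheeger and D. G. Ebin, {\it Comparison theorems in Riemannian geometry}, North-Holland, Amsterdam, 1975.

\bibitem[CMS]{CMS} D. Cordero-Erausquin, R. J. McCann and M. Schmuckenschl\"ager, {\it A Riemannian interpolation inequality \`a la Borell, Brascamp and Lieb}, Invent. Math. 146 (2001), 219--257.

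\bibitem[FT]{FT} L. Fejes T\'oth, {\it Exploring a planet}, Amer. Math. Monthly 80 (1973), 1043--1044.

\bibitem[GKP]{GKP} A. Glazyrin, R. Karasev and A. Polyanskii, {\it Covering by planks and avoiding zeros of polynomials}, Int. Math. Res. Not. (2023), 11684--11700.

\bibitem[JP]{JP} Z. Jiang and A. Polyanskii, {\it Proof of L\'aszl\'o Fejes T\'oth's zone conjecture}, Geom. Funct. Anal. 27 (2017), 1367--1377.

\bibitem[K]{Kad} V. Kadets, {\it Coverings by convex bodies and inscribed balls}, Proc. Amer. Math. Soc. 133 (2005), 1491--1495.

\bibitem[M]{Mu} H. F. M\"unzner, {\it Isoparametrische Hyperfl\"achen in Sph\"aren}, Math. Ann. 251 (1980), 57--71.

\bibitem[OM]{OM} O. Ortega-Moreno, {\it An optimal plank theorem}, Proc. Amer. Math. Soc. 149 (2021), 1225--1237.

\bibitem[Z]{Z} Y. Zhao, {\it Exploring a planet, revisited}, Amer. Math. Monthly 129 (2022), 678--680.

\end{thebibliography}

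\end{document}
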